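\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\TL}{\tilde{O}}
\newcommand{\DIA}{\diamond}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\QU}{\textsc{Query}}
\newcommand{\HIT}{\textsc{HitSet}}
\newcommand{\CA}{\textsc{Cand}}
\newcommand{\DO}{\textsc{Do}}
\newcommand{\RAD}{\mathrm{Rad}}
\newcommand{\BA}{\mathrm{Ball}}

\title{Near Optimal Distance Oracles with Constant Query Time\\ for Any Fixed Number of Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $f$, we give a deterministic $f$-fault tolerant distance oracle for undirected graphs with arbitrary non-negative edge weights. It occupies $\TL(n^2)$ space\footnote{$\TL$ hides factors polylogarithmic in $n$, whose exponent may depend on $f$. No bound of ours depends on the weights.} and reports, in $O(1)$ worst-case time, the exact distance between two vertices after the failure of any $f$ edges. For unweighted graphs the space drops to $O(n^2(\log\log n)^4)$. Both oracles can be built in polynomial time, with an exponent independent of $f$.

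For more than one fault, $\TL(n^2)$ space and $O(1)$ query time had been achieved together only for two faults in unweighted graphs, with high probability, by Dey and Gupta [ESA 2024]. For general $f$, earlier oracles needed either $O(n^4)$ space or at least polylogarithmic query time.
\end{abstract}

\section{Introduction}

Links in a network fail from time to time, but usually only a few are down at once. It is then wasteful to recompute shortest paths from scratch. We would rather preprocess the network once, so that distances can be read off quickly whichever links have failed.

Formally, we are given an undirected graph $G$ with $n$ vertices and $m$ edges, and a number $f$. We want a data structure for the following queries.
\begin{center}
$\QU(s,t,F)$: report the distance from $s$ to $t$ in $G\setminus F$, where $F$ is a set of at most $f$ edges.
\end{center}
Such a structure is an \emph{$f$-fault tolerant distance oracle}, or $\DO(f)$. Its main costs are its space and its query time. Since the distances of an unweighted graph determine the graph, $\Omega(n^2)$ bits are needed even without faults. The natural goal for constant $f$ is therefore near-quadratic space and constant query time. Table~\ref{table} lists the closest results.

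\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|p{3.7cm}|c|}
\hline
Oracle & Space & Query time & Remarks & Ref\\
\hline
$\DO(1)$ & $O(n^2\log n)$ & $O(1)$ & weighted, also directed & \cite{DTCR08}\\
$\DO(1)$ & $O(n^2)$ & $O(1)$ & weighted, also directed & \cite{DZ17}\\
$\DO(2)$ & $O(n^2\log^3 n)$ & $O(\log n)$ & weighted, also directed & \cite{DP09}\\
$\DO(2)$ & $\TL(n^2)$ & $O(1)$ & unweighted, randomised & \cite{DGdual}\\
$\DO(f)$ & $O(fn^4)$ & $f^{O(f)}$ & weighted & \cite{DR22}\\
$\DO(f)$ & $O(f^4n^2\log^2(nW))$ & $(f\log(nW))^{O(f^2)}$ & weights in $\{1,\dots,W\}$ & \cite{DGstoc}\\
\hline
$\DO(f)$ & $n^2(f\log n)^{O(f)}$ & $f^{O(f^3)}$ & weighted & Thm.~\ref{thm:main}\\
$\DO(f)$ & $f^{O(1)}n^2(\log\log n)^4$ & $f^{O(f^3)}$ & unweighted & Thm.~\ref{thm:unw}\\
\hline
\end{tabular}
\caption{Exact fault-tolerant distance oracles. Space is measured in words.}
\label{table}
\end{table}

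Duan and Ren \cite{DR22} obtained constant query time for every constant $f$, using $O(n^4)$ space. Dey and Gupta \cite{DGstoc} reduced the space to near-quadratic, at the price of polylogarithmic query time and a dependence on the largest weight. In \cite{DGdual} they met both goals for two faults in unweighted graphs, using randomisation. Other work handles many more faults, but with query time polynomial in $n$ \cite{BS19} or with approximate answers \cite{HLRS26}. We meet both goals for every constant number of faults and all weights, without randomisation.

\begin{theorem}\label{thm:main}
For every $f\ge2$ and every undirected graph with non-negative real edge weights, there is a deterministic $f$-fault tolerant exact distance oracle with $n^2(f\log n)^{O(f)}$ space and $f^{O(f^3)}$ query time. It can be built in $n^{O(1)}(f\log n)^{O(f)}$ time. In particular, for constant $f$ the space is $\TL(n^2)$ and the query time is $O(1)$.
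\end{theorem}

In the unweighted setting of \cite{DGdual}, we can also remove every $\log n$ factor from the space.

\begin{theorem}\label{thm:unw}
For every $f\ge2$ and every undirected unweighted graph, there is a deterministic $f$-fault tolerant exact distance oracle with $f^{O(1)}n^2(\log\log n)^4$ space and $f^{O(f^3)}$ query time. It can be built in $(fn)^{O(1)}$ time.
\end{theorem}

The constants hidden in the exponents are absolute. Duan and Ren build their oracle in $m^{f+O(1)}$ time and ask whether this can be improved \cite{DR22}. Our preprocessing bounds show that the exponent need not grow with $f$.

Some gaps remain. We do not reach $O(n^2)$ space. The power of $\log n$ in Theorem~\ref{thm:main} grows with $f$, unlike in \cite{DGstoc}. Our query time also grows faster with $f$ than that of \cite{DR22}.

\section{Overview}

We write $st$ for the shortest path from $s$ to $t$, and $st\DIA F$ for the shortest such path avoiding $F$. The length of a path $P$ is $|P|$. Suppose we are looking for $P=st\DIA F$.

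\subsection{Overview of the approach in \cite{DR22} and \cite{DGdual}}

The path $P$ consists of $O(f)$ segments, each a shortest path of $G$ or a single edge \cite{ABKCM02}. Duan and Ren look for an \emph{intermediate} vertex, one lying between the first and the last segment, and recurse on its two sides. Their tool is the \emph{maximiser}. Fix a set $Z$ of protected edges, and store the $f$ edges outside $Z$ whose failure makes the distance from $s$ to $t$ largest. If $F$ also avoids $Z$, then either $P$ has this largest length, or $P$ uses a stored edge. In the second case we have found an edge of $P$ outside $Z$.

So we want a set $Z$ that avoids $F$ and contains the first and last segments of $P$. Duan and Ren describe it by two vertices at each end of $P$, which costs $O(n^4)$ space. Dey and Gupta \cite{DGdual} move the source along $P$ to a \emph{landmark}. There are only $\TL(n/2^j)$ landmarks of level $j$, so each can afford a separate maximiser for $2^j$ exact positions of one fault.

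\subsection{Overview of our approach}

A landmark can pay for the exact position of only one fault. To pass a second fault we must move the source again, and from the new source the first fault may be in the way once more. The main difficulty is to bound the number of these moves independently of $n$.

A \emph{state} is a landmark $x$ together with one exact depth $k$. There are $\TL(n)$ states. For each of them we cut the shortest path tree of $x$ into paths, called pieces, so that any path from the root meets polylogarithmically many pieces. The state is \emph{clean} if the rest of the first segment of $P$ enters no piece that holds a fault. Given a clean state at each end of $P$, one table lookup makes the progress we need (Section~\ref{sec:getint}).

If the state is not clean, a fault $a$ lies in a piece that $P$ enters. We move to a landmark just above that piece, and spend the new exact depth on the first fault $b$ that is in the way from there. The depth identifies $b$ among the vertices of its piece. Hence the new state can cut the tree below that piece at radii chosen with knowledge of $b$.

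To see why this helps, imagine cuts at all radii $(1+\epsilon)^i$ and $|xb|\pm(1+\epsilon)^i$. If some fault $a$ is still in the way, then $P$ comes much closer to $a$ than $b$ is. After that, $b$ cannot get in the way ahead of $a$ again. With arbitrary weights these are too many cuts. We replace them by polylogarithmically many radii, derived from the scales at which balls double in size, and prove that each ordered pair $(a,b)$ causes at most seven moves (Lemma~\ref{lem:stall}). So $O(f^2)$ moves lead to a clean state. The moves use no maximisers, and therefore the two ends of $P$ do not interfere with each other.

For fast preprocessing, we let a maximiser hold $O(f^6)$ edges instead of $f$ (Section~\ref{sec:max}). Unweighted graphs allow a much smaller table, described in Section~\ref{sec:unw}.

\section{Preliminaries}

We assume that $G=(V,E)$ is simple and connected and that $n\ge4$. Logarithms are to base 2. A word holds an address or a path length. Lengths are only added and compared, at unit cost.

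To break ties, we add $2^i\eta$ to the weight of the $i$-th edge, where $\eta>0$ is infinitesimal. Then all weights are positive and paths with different edge sets have different lengths. In particular $st$ and $st\DIA F$ are unique, and the subpath $P[x,y]$ of $P=st\DIA F$ equals $xy\DIA F$. The perturbation is carried symbolically during preprocessing, with polynomial overhead. The query algorithm reads only unperturbed lengths.

Let $T_x$ be the shortest path tree rooted at $x$, and let $T_x(v)$ be its subtree rooted at $v$. The \emph{depth} of $v$ is the number of edges of $xv$. A \emph{root path} is a path of $T_x$ starting at $x$. Every non-leaf vertex selects one child with a largest subtree, and the edges to its other children are \emph{light}. Removing the light edges splits $T_x$ into \emph{heavy paths}, and a root path meets $O(\log n)$ of them \cite{ST83}. We put $\BA(x,r)=\{v:|xv|\le r\}$.

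Let $V(F)$ be the set of endpoints of the faulty edges. A vertex is \emph{blocked} in $T_x$ if the edge to its parent is in $F$. There are at most $f$ blocked vertices, and all lie in $V(F)$. We store the edge weights and, for every tree, the parents, depths, distances and preorder intervals. This takes $O(n^2)$ space. In $O(f)$ time we can then list the blocked vertices of $T_x$, or test whether $xv$ avoids $F$.

\begin{definition}[Segments and rank]
A \emph{segment} is a single edge or a shortest path of $G$ with at least one edge. The \emph{rank} of a path is the least number of segments whose concatenation is that path.
\end{definition}

\begin{theorem}[Theorem 2 in \cite{ABKCM02}]\label{thm:afek}
If $|F|\le f$, then $st\DIA F$, when it exists, is a concatenation of at most $f+1$ shortest paths of $G$ interleaved with at most $f$ edges. So its rank is at most $2f+1$.
\end{theorem}

\begin{definition}[Landmark vertices]
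Let $\LL_0=V$. For $1\le j\le\log n$, let $\LL_j$ be a set of $O(n\log n/2^j)$ vertices that meets every shortest path with $2^j$ vertices.
\end{definition}

There are at most $n^2$ such paths, so the greedy hitting set algorithm finds $\LL_j$. The next inequality is a relative of the trapezoid argument in \cite{DGdual}.

\begin{lemma}\label{lem:spoke}
Let $v,x,w$ appear in this order on a shortest path, possibly with coincidences. If $w$ lies on $xc$, then $|xw|\le|vc|$.
\end{lemma}
\begin{proof}
We have $|vx|+|xw|=|vw|\le|vc|+|cw|=|vc|+|xc|-|xw|\le 2|vc|+|vx|-|xw|$.
\end{proof}

\section{Oracle for $f$ faults}\label{sec:oracle}

This section contains the parts common to both oracles. Let $P=st\DIA F$ have rank $g\ge2$, and fix a decomposition $P_1,\dots,P_g$ into segments. A vertex $v$ of $P$ is \emph{intermediate} if it lies between the end of $P_1$ and the start of $P_g$, inclusive. Then $P[s,v]$ and $P[v,t]$ both have rank less than $g$.

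Let $S=P_1$ if $P_1$ is a shortest path, and let $S$ be the single vertex $s$ otherwise. Define $S'$ in the same way from $P_g$, oriented away from $t$. Thus $S$ and $S'$ are shortest paths avoiding $F$, and every edge of $P$ outside them has an intermediate endpoint. For $x\in S$, let $S_x$ be the suffix of $S$ starting at $x$. It is a root path of $T_x$ and contains no vertex blocked in $T_x$. All notions defined for $S$ apply to $S'$ as well.

A vertex set $H$ \emph{spans} a path if the path is a concatenation of segments whose endpoints are in $H$. It \emph{settles} $P$ if it spans $P$ or contains an intermediate vertex. Our goal is a procedure $\HIT(s,t,F)$ that runs in $f^{O(f^2)}$ time and returns a set containing $s$ and $t$, which settles $P$ whenever $P$ exists and has rank at least 2. Section~\ref{sec:time} turns such a procedure into a query algorithm.

\subsection{Maximisers in polynomial time}\label{sec:max}

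We use iterative reweighting \cite{Clarkson95,BG95}. Its use for hitting unique shortest paths goes back to \cite{ADFGW11}. We first need small nets for segments.

\begin{lemma}\label{lem:net}
Give the edges non-negative masses with total 1, and let $1/\epsilon$ be a positive integer. In polynomial time we can find at most $8/\epsilon^3$ edges of positive mass such that every segment of mass at least $\epsilon$ contains one of them.
\end{lemma}
\begin{proof}
There are $O(n^2)$ segments. Greedily choose a maximal family of segments of mass at least $\epsilon$, any two of which share mass less than $\epsilon^2/4$. The family has fewer than $2/\epsilon$ members, since the union of $2/\epsilon$ members would have mass at least $2-\frac{2}{\epsilon^2}\cdot\frac{\epsilon^2}{4}>1$.

Scan each member, and pick the current edge whenever the mass seen since the previous pick reaches $\epsilon^2/4$. This picks at most $4/\epsilon^2$ edges per member, and hits each of its subpaths of mass at least $\epsilon^2/4$. By maximality, every segment of mass at least $\epsilon$ shares mass at least $\epsilon^2/4$ with some member. Since shortest paths are unique, the shared edges form a subpath, which is hit.
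\end{proof}

\begin{lemma}[Maximiser]\label{lem:max}
Given $x,y\in V$ and $Z\subseteq E$, we can compute in $(fn)^{O(1)}$ time a set $N\subseteq E\setminus Z$ of $O(f^6)$ edges, and at most one path $Q$ given as at most $2f+1$ segments, with the following property. For every $F\subseteq E\setminus Z$ with $|F|\le f$, the path $xy\DIA F$, if it exists, equals $Q$ or contains an edge of $N$.
\end{lemma}
\begin{proof}
If $Z=E$, take $N=\emptyset$ and $Q=xy$. Otherwise give mass 0 to the edges of $Z$ and mass 1 to the others. Perform $T=\lceil6f\ln m\rceil+1$ rounds.

In round $i$, apply Lemma~\ref{lem:net} to the normalised masses with $\epsilon=1/(2f(2f+1))$, and call the result $N_i$. Let $Q_i$ be the shortest path from $x$ to $y$ that has rank at most $2f+1$ and avoids $N_i$. It is found by $2f+1$ Bellman--Ford iterations over the segments avoiding $N_i$. The resulting walk is simple, because removing a cycle does not increase the number of segments. If $Q_i$ does not exist, return $N=N_i$ and no path, which is correct by Theorem~\ref{thm:afek}. Otherwise double the mass of each edge of $Q_i$. After the last round, return the pair $(N,Q)=(N_i,Q_i)$ with the longest $Q_i$.

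Each $Q_i$ carries at most a $1/(2f)$ fraction of the current mass, so the final total is at most $me^{T/(2f)}<2^{T/f}$. If $F$ met every $Q_i$, one edge of $F$ would end with mass at least $2^{T/f}$. So some $Q_i$ avoids $F$, and $|Q|\ge|Q_i|\ge|xy\DIA F|$. If $xy\DIA F$ avoids $N$, then also $|Q|\le|xy\DIA F|$ by Theorem~\ref{thm:afek}. The two paths then have the same length, so they coincide.
\end{proof}

\subsection{Probes}

The edges we want to protect depend on $S$, which we do not know. A probe lets the maximisers fill in a bounded number of unknown choices.

\begin{definition}[Probe]
A \emph{probe} with base $x$ consists of pairwise disjoint sets of edges of $T_x$: one \emph{core} and any number of \emph{blocks}. The blocks are grouped into \emph{layers}, and each root path has edges in at most one block of each layer.

If $x\in S$, the \emph{zone} of the probe is the union of the core and the blocks that share an edge with $S_x$. The probe is \emph{safe} for $S$ if $x\in S$ and the zone is disjoint from $F$. An \emph{exit} is the lower endpoint, in $T_x$, of an edge of $S_x$ outside the zone.
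\end{definition}

\begin{lemma}\label{lem:probe}
Let $p$ and $q$ be probes with $\kappa$ layers in total. In $n^{O(1)}f^{O(\kappa+1)}$ time we can compute a set $\DD(p,q)$ of $f^{O(\kappa+1)}$ vertices with the following property. For every query in which $p$ is safe for $S$ and $q$ is safe for $S'$, either $\DD(p,q)\cup\{s,t\}$ settles $P$, or $\DD(p,q)$ contains an exit of $p$ or of $q$.
\end{lemma}
\begin{proof}
Let $x$ and $y$ be the bases. We build a search tree. A node is a choice of at most one block from each of the $\kappa$ layers, and the root chooses nothing. At a node, let $Z$ be the union of the two cores and the chosen blocks. Compute $N$ and $Q$ for $(x,y,Z)$ by Lemma~\ref{lem:max}. Add to $\DD(p,q)$ the vertices $x,y$, the endpoints of the edges of $N$, and the endpoints of the segments of $Q$. For each block that contains an edge of $N$ and whose layer has no chosen block, create a child that chooses this block too. The tree has depth at most $\kappa$, and each node has at most $2|N|=O(f^6)$ children. The size and time bounds follow.

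Now fix a query for which both probes are safe. Call a node \emph{correct} if its chosen blocks of $p$ each share an edge with $S_x$, and those of $q$ each share an edge with $S'_y$. The root is correct, so there is a correct node without a correct child. At this node $Z\cap F=\emptyset$. By Lemma~\ref{lem:max}, $P[x,y]=xy\DIA F$ equals $Q$ or contains an edge $e\in N$.

In the first case $\DD(p,q)\cup\{s,t\}$ spans $P$, as $P[s,x]$ and $P[y,t]$ are shortest paths. In the second case, if $e$ is outside $S$ and $S'$, it has an intermediate endpoint. Otherwise assume by symmetry that $e$ lies on $S_x$. Since $e\notin Z$, it is neither in the core of $p$ nor in a chosen block. Suppose it is in another block of $p$. This is the only block of its layer that shares an edge with $S_x$, so the layer has no chosen block. Choosing this block gives a correct child, a contradiction. Hence $e$ is outside the zone of $p$, and its lower endpoint is an exit.
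\end{proof}

\section{Finding a clean state}\label{sec:clean}

In this section $S$ can be any shortest path that starts at $s$ and avoids $F$.

\subsection{The radii}

For a vertex $v$, sort its distances to all $n$ vertices in increasing order, starting with $|vv|=0$. The entries in positions $1,2,4,8,\dots$ are the \emph{critical radii} of $v$. Such radii are familiar from metric embeddings \cite{Bourgain85}.

\begin{lemma}\label{lem:crit}
Let $u\ne v$ and $D=|uv|$.
\begin{enumerate}
\item[(a)] If $\alpha$ is the largest critical radius of $v$ that is at most $2D$, then $u$ has a critical radius in $[D-\alpha,D+\alpha]$.
\item[(b)] At least one of $u$ and $v$ has a critical radius in $[D/2,2D]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $\alpha\ge D$, the radius 0 works. Otherwise let $U=\{w:|uw|<D-\alpha\}$. This is a non-empty subset of $\BA(v,2D)\setminus\BA(v,\alpha)$. By the choice of $\alpha$, the set $\BA(v,\alpha)$ contains more than half of $\BA(v,2D)$, so it is larger than $U$. Both $U$ and $\BA(v,\alpha)$ lie in $\BA(u,D+\alpha)$, which therefore has more than $2|U|$ vertices. The power of two in $(|U|,2|U|]$ is the position of the required radius.

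(b) If $\alpha\ge D/2$, take $\alpha$. Otherwise use (a).
\end{proof}

Put all the distinct distances of $G$, including 0, into one balanced binary search tree. Let $\Lambda(v)$ consist of the critical radii of $v$ and all their ancestors in this tree. Then $|\Lambda(v)|=O(\log^2n)$. The least common ancestor of two keys lies between them, which proves the following.

\begin{lemma}\label{lem:shared}
If $\alpha$ is a critical radius of $u$, $\beta$ is a critical radius of $v$, and $\alpha\le\beta$, then $\Lambda(u)\cap\Lambda(v)$ contains some $\theta\in[\alpha,\beta]$.
\end{lemma}

For a set $X$ of lengths, let
\[
\langle X\rangle=\Big\{\frac{i\alpha+j\beta}{200}\ :\ \alpha,\beta\in X,\ \ i,j\in\mathbb{Z},\ \ |i|,|j|\le4000\Big\}.
\]
We will cut $T_x$ at radii from the sets
\[
\RAD(x)=\langle\Lambda(x)\rangle\qquad\text{and}\qquad\RAD(x,b)=\langle\Lambda(b)\cup\{|xb|\}\rangle .
\]
Each has $O(\log^4n)$ elements.

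\subsection{A pair of faults stalls us at most seven times}

\begin{definition}[Stall]
Let $a\ne b$ be vertices. A \emph{stall} for $(a,b)$ is a triple $(x,u,z)$ of vertices appearing in this order on $S$, with $z\ne u$ but possibly $x=u$, such that:
\begin{enumerate}
\item[(S1)] $u$ lies on $xb$, and every $r\in\RAD(x)$ with $r\le|xb|$ satisfies $r\le|xu|$;
\item[(S2)] $z$ lies on $xa$, and every $r\in\RAD(x,b)$ with $r\le|xa|$ satisfies $r\le|xz|$.
\end{enumerate}
Stalls $(x_i,u_i,z_i)$ are \emph{successive} if each $x_{i+1}$ equals $z_i$ or comes after it on $S$.
\end{definition}

\begin{lemma}\label{lem:stall}
A sequence of successive stalls for the same pair $(a,b)$ has at most seven members.
\end{lemma}
\begin{proof}
Let $\rho=|ab|$. For a stall $(x_i,u_i,z_i)$, write
\[
A_i=|x_ia|,\qquad B_i=|x_ib|,\qquad \ell_i=|x_iu_i|,\qquad L_i=|x_iz_i| .
\]
Then $\ell_i<L_i\le A_i$ and $|A_i-B_i|\le\rho\le A_i+B_i$. We split the stalls into three classes. Within each case, we number the stalls of that class $1,2,\dots$ along $S$.

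\medskip\noindent\textbf{Case 1: at most one stall has $A_i>20B_i$.}
Suppose there are two. By (S2), $20B_1\le L_1\le|x_1x_2|\le B_1+B_2$. Hence $B_1\le B_2/19$, and $B_2>0$ because $L_1>0$. It follows that
\[
L_1\le|x_1x_2|<2B_2\qquad\text{and}\qquad A_1\ge A_2-|x_1x_2|>18B_2 .
\]
By Lemma~\ref{lem:crit}(b), $x_2$ or $b$ has a critical radius $\gamma\in[B_2/2,2B_2]$. If it belongs to $x_2$, then (S1) gives $\ell_2\ge\gamma/2\ge B_2/4>B_1$. But $\ell_2\le B_1$ by Lemma~\ref{lem:spoke}. If it belongs to $b$, then $4\gamma\le A_1$, and (S2) gives $L_1\ge4\gamma\ge2B_2$. Both are contradictions.

\medskip\noindent\textbf{Case 2: at most one stall has $B_i>20A_i$.}
Suppose there are two, and let $D=|x_1x_2|\ge L_1>0$. We have
\[
20D\le20(A_1+A_2)<B_1+B_2\le2\min\{B_1,B_2\}+D,
\]
so $B_1,B_2>9D$.

One of $x_1,x_2$ has a critical radius $\gamma\in[D/2,2D]$. It is not $x_1$, for then $3\gamma\le B_1$ and (S1) would give $\ell_1\ge3\gamma>D$. So it is $x_2$. Also, one of $x_2,b$ has a critical radius $\gamma'\in[B_2/2,2B_2]$. It is not $x_2$, for then (S1) would give $\ell_2\ge\gamma'/2\ge B_2/4>A_2$. So it is $b$.

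Since $\gamma<\gamma'$, Lemma~\ref{lem:shared} gives $\theta\in\Lambda(x_2)\cap\Lambda(b)$ with $\gamma\le\theta\le\gamma'$. As $\theta/2\le B_2$, (S1) gives $\theta/2\le\ell_2\le A_2<B_2/20$. So $3\theta\le B_2$, and (S1) again gives $3\theta\le\ell_2$. By Lemma~\ref{lem:spoke}, $\ell_2<L_2\le A_1$. We can therefore apply (S2) to the first stall with $r=3\theta$. This yields $L_1\ge3\theta\ge3\gamma>D$, a contradiction.

\medskip\noindent\textbf{Case 3: at most five stalls have $B_i/20\le A_i\le20B_i$.}
Suppose there are six. Each has $A_i\ge\rho/21$. The set $\RAD(x_i,b)$ contains all multiples of $B_i/200$ between 0 and $20B_i$. So (S2) gives $L_i\ge A_i-B_i/200\ge\frac9{10}A_i$. By Lemma~\ref{lem:spoke},
\begin{equation}\label{eq:shrink}
A_i\le\tfrac{10}{9}\,|va|\qquad\text{for every $v\in S$ up to and including $x_i$.}
\end{equation}
Since $|z_ia|\le A_i/10$, this implies $A_{i+1}\le A_i/9$. We show below that $A_4\le10\rho/3$. Then $A_6\le10\rho/243<\rho/21$, which is the desired contradiction.

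The bound on $A_4$ is immediate if $A_3\le4\rho$. So assume $A_3>4\rho$, which gives $3\rho<B_3<\frac54A_3$. We first claim that
\begin{equation}\label{eq:gap}
\Lambda(b)\cap[\rho,2B_3]=\emptyset .
\end{equation}
Suppose $\lambda$ is in this set. Then $B_1-\lambda\le A_1$, so (S2) gives $L_1\ge B_1-\lambda$. Thus $|z_1a|=A_1-L_1\le\rho+\lambda\le4B_3<5A_3$. But \eqref{eq:shrink} gives $A_3\le A_2/9\le\frac{10}{81}|z_1a|<A_3$. This proves \eqref{eq:gap}.

Let $\alpha$ be the largest critical radius of $b$ that is at most $2B_3$. By \eqref{eq:gap}, $\alpha<\rho$. By Lemma~\ref{lem:crit}(a), $x_3$ has a critical radius $\beta$ with $|\beta-B_3|\le\alpha$. In particular $\alpha<\beta\le2B_3$. Lemma~\ref{lem:shared} gives $\theta\in\Lambda(b)\cap\Lambda(x_3)$ with $\alpha\le\theta\le\beta$, and $\theta<\rho$ by \eqref{eq:gap}. Now $\beta-\theta\in\RAD(x_3)$ and
\[
B_3-2\rho\le\beta-\theta\le B_3 .
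\]
By (S1), $\ell_3\ge B_3-2\rho$. So $|u_3b|\le2\rho$ and $|u_3a|\le3\rho$. Taking $v=u_3$ in \eqref{eq:shrink} gives $A_4\le10\rho/3$.
\end{proof}

\subsection{States and their pieces}

We partition $T_x$ by cutting edges, and call the components \emph{pieces}. To \emph{cut at radius $r$} is to cut every edge from a parent $v$ to a child $v'$ with $|xv|<r\le|xv'|$. To \emph{cut at depth $k$} is to cut the edge above every non-root vertex of depth $k$. Either operation cuts at most one edge of any root path.

\begin{definition}[Basic pieces]
The \emph{basic pieces} of $T_x$ are obtained by cutting all light edges, cutting at the depths $1,2,4,8,\dots$, and cutting at all radii in $\RAD(x)$.
\end{definition}

Each basic piece is a subpath of a heavy path, and a root path meets $O(\log^4n)$ of them. The vertex of a piece nearest to the root is its \emph{top}.

\begin{definition}[State]
A \emph{state} is a pair $(x,k)$, with $k$ an integer, such that $x\in\LL_j$ and $0\le k<2^{j+1}$ for some $j$.
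\end{definition}

There are at most $\sum_j|\LL_j|2^{j+1}=O(n\log^2n)$ states. A state $(x,k)$ refines the basic pieces of $T_x$ in two stages.

\begin{enumerate}
\item \textbf{Coarse pieces.} Cut at depth $k$. Also, for every vertex $b$ of depth $k$, let $u$ be the top of the basic piece of $b$, and cut at all radii in $\RAD(x,b)$, \emph{but only inside the subtree $T_x(u)$}. The radii are still measured from $x$.

\item \textbf{Fine pieces.} Number the vertices of each coarse piece $0,1,2,\dots$ from the top. Split the piece into the single vertex 0 and the \emph{runs} of vertices numbered $[2^j,2^{j+1})$, for $j\ge0$. For each non-empty run, choose a vertex $x'\in\LL_j$ among the vertices numbered $0,\dots,2^j-1$. One exists because these vertices form a shortest path. The run is also a downward path in $T_{x'}$, at depths less than $2^{j+1}$. Cut those of its edges that join different basic pieces of $T_{x'}$. We call $x'$ the \emph{landmark} of each resulting piece.
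\end{enumerate}

So every fine piece with at least two vertices has a landmark $x'$. This landmark is a proper ancestor of the piece, it lies in the same coarse piece, and the fine piece is contained in a single basic piece of $T_{x'}$.

The \emph{level} of a vertex $v$, and of its fine piece, is the number of fine pieces met by $xv$.

\begin{lemma}\label{lem:levels}
All levels are at most $\Delta$, for some $\Delta=O(\log^{10}n)$.
\end{lemma}
\begin{proof}
Fix a root path. The cuts made for a vertex $b$ in the first stage affect it only if it meets the heavy path of $b$. It meets $O(\log n)$ heavy paths, each with at most one vertex of depth $k$. So it meets $O(\log^5n)$ coarse pieces. Each coarse piece has $O(\log n)$ runs, and each run splits into $O(\log^4n)$ fine pieces.
\end{proof}

\subsection{Reaching a clean state}

\begin{definition}[Clean states and successors]
A state $(x,k)$ is \emph{clean} for $S$ if $x\in S$ and none of its fine pieces contains both a vertex of $S_x$ and a vertex blocked in $T_x$.

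A state $(x',k')$ is a \emph{successor} of $(x,k)$ if $x'$ is the landmark of a fine piece of $(x,k)$ containing a vertex blocked in $T_x$, and $k'$ is the depth in $T_{x'}$ of a vertex blocked in $T_{x'}$.
\end{definition}

A state has at most $f^2$ successors. They depend on $F$ but not on $S$.

\begin{lemma}\label{lem:reach}
Some state that is clean for $S$ can be reached from $(s,0)$ by at most $28f^2$ successor steps.
\end{lemma}
\begin{proof}
We define states $(x_i,k_i)$ with $x_i\in S$, starting from $(x_0,k_0)=(s,0)$ and stopping at the first clean one.

Suppose $(x_i,k_i)$ is not clean. Then one of its fine pieces contains a blocked vertex $a_i$ and a vertex $w$ of $S_{x_i}$. These vertices are different, so the piece has a landmark $x_{i+1}\in\LL_j$, where $j$ is the index of its run. The landmark is an ancestor of $w$, so it lies on $S_{x_i}$. It is also a proper ancestor of $a_i$, so $a_i$ is blocked in $T_{x_{i+1}}$ as well. Moreover $a_i$ and $w$ lie in one basic piece of $T_{x_{i+1}}$.

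Among the basic pieces of $T_{x_{i+1}}$ met by $S_{x_{i+1}}$, take the first that contains a blocked vertex. Let $u_{i+1}$ be its top, let $b_{i+1}$ be its highest blocked vertex, and let $k_{i+1}$ be the depth of $b_{i+1}$. The depth of $u_{i+1}$ is at most that of $w$, which is less than $2^{j+1}$. Basic pieces are cut at depth $2^{j+1}$, so $k_{i+1}<2^{j+1}$. Hence $(x_{i+1},k_{i+1})$ is a state, and it is a successor of $(x_i,k_i)$.

We claim that if $i\ge1$ and $(x_i,k_i)$ is not clean, then $(x_i,u_i,x_{i+1})$ is a stall for $(a_i,b_i)$. Condition (S1) holds because $u_i$ and $b_i$ lie in one basic piece of $T_{x_i}$.

The cut at depth $k_i$ divides this basic piece into two parts. The upper part has no blocked vertex. The lower part starts at the blocked vertex $b_i$, so it is disjoint from $S_{x_i}$. The fine piece of $a_i$ can therefore lie in neither part. By the choice of $u_i$, it lies in a basic piece that $S_{x_i}$ meets later, and hence inside $T_{x_i}(u_i)$. It follows that $a_i\ne b_i$, that $x_{i+1}$ comes strictly after $u_i$, and that the cuts at $\RAD(x_i,b_i)$ were applied to this later piece. Since $x_{i+1}$ is an ancestor of $a_i$ in the same coarse piece, (S2) holds. This proves the claim.

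These stalls are successive, and $a_i,b_i\in V(F)$. By Lemma~\ref{lem:stall} there are at most $7\cdot2f(2f-1)<28f^2$ of them. So the sequence stops at some $i\le28f^2$.
\end{proof}

\section{From a clean state to an intermediate vertex}\label{sec:getint}

For a state $\sigma=(x,k)$ and a set $I\subseteq\{1,\dots,\Delta\}$ with $|I|\le f$, define a probe $p(\sigma,I)$ with base $x$ as follows. Its core consists of the tree edges whose lower endpoint has a level outside $I$. It has one layer for each $i\in I$. This layer has one block for each fine piece of level $i$, consisting of the tree edges whose lower endpoint is in that piece. A root path meets at most one piece of each level, so this is a probe. We store $\DD(p,q)$ for every pair of these probes.

Given $F$, let $I(\sigma)$ be the set of levels, in $\sigma$, of the vertices blocked in $T_x$.

\begin{algorithm}[H]
\caption{$\HIT(s,t,F)$}\label{alg:hit}
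$\Sigma_s\leftarrow$ the states within $28f^2$ successor steps of $(s,0)$\;
$\Sigma_t\leftarrow$ the states within $28f^2$ successor steps of $(t,0)$\;
\Return $\{s,t\}\cup\bigcup_{\sigma\in\Sigma_s,\ \tau\in\Sigma_t}\DD\big(p(\sigma,I(\sigma)),\,p(\tau,I(\tau))\big)$\;
\end{algorithm}

\begin{lemma}\label{lem:hit}
If $P=st\DIA F$ exists and has rank at least 2, the output of Algorithm~\ref{alg:hit} settles $P$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:reach}, some $\sigma=(x,k)\in\Sigma_s$ is clean for $S$. Consider the probe $p(\sigma,I(\sigma))$. The lower endpoint of a faulty edge of $T_x$ is blocked, so the edge lies in a block. The piece of this block is disjoint from $S_x$, so the block is not in the zone. Hence the probe is safe. Every edge of $T_x$ is in the core or in a block, so the zone contains all of $S_x$, and the probe has no exit. The same holds for some $\tau\in\Sigma_t$ and $S'$. Now apply Lemma~\ref{lem:probe}.
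\end{proof}

\section{Space and preprocessing time}\label{sec:space}

For each state and each vertex, we store the level of the vertex and the landmark of its fine piece. This takes $O(n^2\log^2n)$ space. The radii are discarded after preprocessing.

There are $O(n\log^2n)\cdot(\Delta+1)^f=n(\log n)^{O(f)}$ probes, each with at most $f$ layers. By Lemma~\ref{lem:probe}, each pair needs $f^{O(f)}$ words and $n^{O(1)}f^{O(f)}$ preprocessing time. The landmarks, radii and pieces take $n^{O(1)}$ time to compute. So the space is $n^2(f\log n)^{O(f)}$, and the preprocessing time is $n^{O(1)}(f\log n)^{O(f)}$.

No hashing is needed. For each $x$, the values of $k$ that give a state form an interval starting at 0, so we can number the states using one offset per vertex. We encode $I$ as a sorted $f$-tuple padded with zeros. The table $\DD$ is then a plain array.

\section{Time taken by the $\QU$ algorithm}\label{sec:time}

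Listing the successors of a state, or locating a table entry, takes $f^{O(1)}$ time. The sets $\Sigma_s$ and $\Sigma_t$ have size $f^{O(f^2)}$. So Algorithm~\ref{alg:hit} runs in $f^{O(f^2)}$ time.

The rest of this section applies to any procedure $\HIT$ with the guarantee stated in Section~\ref{sec:oracle}. It follows the recursion of \cite{DR22}, but collects vertices instead of lengths. Put $\CA(s,t,1)=\{s,t\}$, and for $i\ge2$ put
\[
\CA(s,t,i)=\bigcup_{v\in\HIT(s,t,F)}\big(\CA(s,v,i-1)\cup\CA(v,t,i-1)\big).
\]
By induction, $\CA(s,t,i)$ contains $s$ and $t$. For $i\ge2$ it therefore contains all of $\HIT(s,t,F)$.

\begin{lemma}\label{lem:cand}
If $P=st\DIA F$ has rank at most $i$, then $\CA(s,t,i)$ spans $P$.
\end{lemma}
\begin{proof}
We use induction on $i$. A path of rank at most 1 is spanned by $\{s,t\}$. Otherwise $\HIT(s,t,F)$ spans $P$ or contains an intermediate vertex $v$. In the latter case $P[s,v]=sv\DIA F$ and $P[v,t]=vt\DIA F$ have rank at most $i-1$, and the induction hypothesis applies to both.
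\end{proof}

To answer $\QU(s,t,F)$, compute $K=\CA(s,t,2f+1)$. This takes $(f^{O(f^2)})^{2f}=f^{O(f^3)}$ time. Build an auxiliary graph on $K$, with one edge for each segment that joins two vertices of $K$ and avoids $F$. Give that edge the unperturbed length of the segment. Each pair of vertices is joined by at most two segments, and each is tested in $O(f)$ time. Return the distance from $s$ to $t$ in the auxiliary graph, which is computed in $O(|K|^2)$ time.

Every path of the auxiliary graph gives a walk of the same length in $G\setminus F$. So the answer is never too small, and it is $\infty$ if $F$ separates $s$ from $t$. Otherwise, by Theorem~\ref{thm:afek} and Lemma~\ref{lem:cand}, $P$ itself is represented in the auxiliary graph, and the answer is exact. Together with Section~\ref{sec:space}, this proves Theorem~\ref{thm:main}.

\section{Unweighted graphs}\label{sec:unw}

To prove Theorem~\ref{thm:unw}, we implement $\HIT$ with far fewer probes. In this section $|uv|$ is the number of edges of $uv$, and the perturbation only selects among shortest paths. Lemma~\ref{lem:spoke} remains valid with the same proof. We assume $F\neq\emptyset$.

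\subsection{The stored probes}

For integers $0\le r\le R$, the probe $[x,r,R]$ has base $x$. Its core consists of the edges of $T_x$ down to depth $r$. It has one layer, with a block for each vertex $z$ of depth $r$. This block consists of the edges of $T_x(z)$ down to depth $R$ in $T_x$. Any exit is thus a vertex of $S_x$ at distance more than $R$ from $x$.

Let $h$ be the least power of two that is at least $\log^2n$. We use three kinds of probes:
\begin{enumerate}
\item $[x,r,R]$, where $x\in V$, $r\le R\le h$, and each of $r,R$ is zero or a power of two;
\item $[x,2^j,R]$, where $2^j\ge h$, $x\in\LL_j$, and $R\in[2^j,2n]$ is a power of two;
\item $[x,R,R]$, where $x\in\LL_j$ for some $2^j\ge h$, and $R\le2^{j+2}$ is a multiple of $h$.
\end{enumerate}
There are $O(n(\log\log n)^2)$ probes of the first kind. Since $|\LL_j|=O(n\log n/2^j)$, there are $O(n\log^2n/h)=O(n)$ of each other kind. We store $\DD(p,q)$ for all pairs, in an array. By Lemma~\ref{lem:probe} with $\kappa=2$, this takes $f^{O(1)}n^2(\log\log n)^4$ space and $(fn)^{O(1)}$ time.

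For each $T_x$ we also store a level ancestor structure, which has size $O(n)$ and returns the ancestor at a given depth in $O(1)$ time \cite{BF04}. For each shortest path with exactly $2^j$ vertices, we store a vertex of $\LL_j$ on it. These additions take $O(n^2)$ space.

\subsection{Walking along the first segment}

Consider a player who knows $s$ and $F$, but not $S$. In each move she plays a stored probe that is safe for $S$. If it has an exit, she is told an arbitrary one. Otherwise the game ends.

\begin{lemma}\label{lem:game}
The player has a deterministic strategy, taking $f^{O(1)}$ time per move, under which the game ends within $O(f^2)$ moves.
\end{lemma}
\begin{proof}
The part of $S$ from $s$ to the farthest exit received is \emph{known}. The player can access it by level ancestor queries in $T_s$. She plays in rounds. A round starts at the farthest known vertex $v$, initially $s$. Let $b$ be a vertex of $V(F)$ nearest to $v$, and let $\delta=|vb|$. Note that
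\begin{equation}\label{eq:safe}
[x,r,R]\text{ is safe whenever }x\in S_v\text{ and }|vx|+R\le\delta,
\end{equation}
since every edge in its zone has an endpoint at distance less than $\delta$ from $v$.

\medskip\noindent\textbf{Step 1: get beyond distance $\delta$ from $v$.}
All probes of this step are safe by \eqref{eq:safe}. If $\delta<2h$, put $w=v$. Otherwise let $r\geq h$ be the largest power of two that is at most $\delta/2$, and make three moves.
\begin{itemize}
\item Play $[v,h,h]$. Now a vertex $x'\in\LL_{\log h}$ on $S_v$ with $|vx'|<h$ is known.
\item Play $[x',h,r]$. Now a vertex $x\in\LL_{\log r}$ on $S_v$ with $|vx|<r$ is known.
\item Play $[x,R,R]$, where $R$ is the largest multiple of $h$ with $|vx|+R\le\delta$. This probe is stored because $R\le\delta<4r$. Let $w$ be the vertex of $S_x$ at distance $R$ from $x$.
\end{itemize}
In both cases $d=\delta-|vw|$ satisfies $0\le d<2h$. If $d=0$, play $[w,0,0]$. Otherwise we cover the gap by two overlapping moves, as in \cite{DTCR08}. Let $d'$ be the largest power of two that is at most $d$. Play $[w,d',d']$, and then play $[w',d',d']$, where $w'$ is the now known vertex of $S_w$ at distance $d-d'$ from $w$. The last exit is at distance more than $\delta$ from $v$. If $\delta=0$, the round ends here.

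\medskip\noindent\textbf{Step 2: approach the next fault ahead.}
If $\delta\ge2h$, keep $x$ and $r$ from Step 1, and let $C$ be the power of two in $[n,2n)$. If $0<\delta<2h$, let $x=v$, let $r$ be the largest power of two that is at most $\delta$, and let $C=h$. In both cases $r>\delta/4$ and $|vx|+r\le\delta$. So the vertex $z$ of $S_x$ at distance $r$ from $x$ is known.

Let $a$ be a blocked vertex of least depth in $T_x(z)$, with $|xa|=\infty$ if there is none. Then $|xa|>r$. Let $R\geq r$ be the largest power of two with $R\le C$ and $R<|xa|$. Play $[x,r,R]$, which is a probe of the first or second kind. Its core avoids $F$ by \eqref{eq:safe} applied to $[x,r,r]$. The block of $z$ avoids $F$ because $R<|xa|$. So the probe is safe.

\medskip\noindent\textbf{Counting the rounds.}
A round has at most six moves. Consider the completed rounds, in which every move received an exit. The \emph{gain} of such a round is the distance from its start to the start of the next round. By Step 1 the gain exceeds $\delta$. At most $2f$ rounds have $\delta=0$, since they start at different vertices of $V(F)$.

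Call any other completed round \emph{capped} if $R=C$ in Step 2. No exit is at distance more than $n$, so a capped round has $\delta<2h$ and gain more than $h$. An uncapped round has $2R\ge|xa|$, so its gain exceeds $|xa|/2$.

Group the capped rounds by $b$, and the uncapped rounds by $(a,b)$. There are $O(f^2)$ groups. Number the rounds of one group $1,\dots,c$ in order, suppose $c\ge3$, and let $g_i$ be their gains. We have $g_1+\dots+g_{c-1}\le|v_1v_c|\le\delta_1+\delta_c$ and $g_1>\delta_1$. Hence
\begin{equation}\label{eq:gain}
g_2+\dots+g_{c-1}<\delta_c .
\end{equation}
Let $i<c$. In a capped group, $g_i>h>\delta_c/2$. In an uncapped group, $z_c$ lies on $x_ca$, so Lemma~\ref{lem:spoke} gives $\delta_c/4<|x_cz_c|\le|x_ia|<2g_i$. Either way $g_i>\delta_c/8$, and \eqref{eq:gain} gives $c\le9$.
\end{proof}

\subsection{The $\HIT$ algorithm}

Run two copies of the strategy, one from $s$ and one from $t$, and start the output with $\{s,t\}$. When the current probes are $p$ and $q$, add $\DD(p,q)$ to the output. Then branch over every vertex of $\DD(p,q)$ and both copies. In each branch, give that vertex to that copy as its exit, and leave the other copy unchanged. Abandon a branch if a step of the strategy is undefined, or if a copy exceeds the bounds of Lemma~\ref{lem:game}. The search has depth $O(f^2)$ and branching factor $f^{O(1)}$, so it takes $f^{O(f^2)}$ time.

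Suppose $P$ exists and has rank at least 2. Take a deepest node of the search that is reached by giving only true exits, for $S$ and $S'$ respectively. Such branches are never abandoned, and both probes at this node are safe. By the choice of the node, $\DD(p,q)$ contains no exit of either probe. By Lemma~\ref{lem:probe}, the output settles $P$. The query algorithm of Section~\ref{sec:time} now completes the proof of Theorem~\ref{thm:unw}.

\begin{thebibliography}{99}\small

\bibitem{ADFGW11} I.~Abraham, D.~Delling, A.~Fiat, A.~V. Goldberg and R.~F. Werneck. VC-dimension and shortest path algorithms. In \emph{ICALP}, 2011.

\bibitem{ABKCM02} Y.~Afek, A.~Bremler-Barr, H.~Kaplan, E.~Cohen and M.~Merritt. Restoration by path concatenation: fast recovery of MPLS paths. \emph{Distributed Computing}, 15(4), 2002.

\bibitem{BF04} M.~A. Bender and M.~Farach-Colton. The level ancestor problem simplified. \emph{Theoretical Computer Science}, 321(1), 2004.

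\bibitem{Bourgain85} J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. \emph{Israel Journal of Mathematics}, 52, 1985.

\bibitem{BS19} J.~van~den Brand and T.~Saranurak. Sensitive distance and reachability oracles for large batch updates. In \emph{FOCS}, 2019.

\bibitem{BG95} H.~Br\"onnimann and M.~T. Goodrich. Almost optimal set covers in finite VC-dimension. \emph{Discrete \& Computational Geometry}, 14, 1995.

\bibitem{Clarkson95} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{Journal of the ACM}, 42(2), 1995.

\bibitem{DTCR08} C.~Demetrescu, M.~Thorup, R.~A. Chowdhury and V.~Ramachandran. Oracles for distances avoiding a failed node or link. \emph{SIAM Journal on Computing}, 37(5), 2008.

\bibitem{DGdual} D.~Dey and M.~Gupta. Near optimal dual fault tolerant distance oracle. In \emph{ESA}, 45:1--45:23, 2024. arXiv:2406.19709.

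\bibitem{DGstoc} D.~Dey and M.~Gupta. Nearly optimal fault tolerant distance oracle. In \emph{STOC}, 2024. arXiv:2402.12832.

\bibitem{DP09} R.~Duan and S.~Pettie. Dual-failure distance and connectivity oracles. In \emph{SODA}, 2009.

\bibitem{DR22} R.~Duan and H.~Ren. Maintaining exact distances under multiple edge failures. In \emph{STOC}, 2022. arXiv:2111.03360.

\bibitem{DZ17} R.~Duan and T.~Zhang. Improved distance sensitivity oracles via tree partitioning. In \emph{WADS}, 2017. arXiv:1605.04491.

\bibitem{HLRS26} B.~Haeupler, Y.~Long, A.~Roeyskoe and T.~Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.

\bibitem{ST83} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{Journal of Computer and System Sciences}, 26(3), 1983.

\end{thebibliography}

\end{document}
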